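\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rP}{\mathrm{P}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\img}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\state}[1]{\par\medskip\noindent\textit{#1}.\ }
\newcommand{\pref}[1]{\S\ref{#1}}
\newtheorem{introtheorem}{Theorem}

\title[Homotopy dimension of the volume filtration]{Persistent Steenrod powers and the \\ homotopy dimension of the volume filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

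\begin{document}

\begin{abstract}
We prove that every family of $k$-cycles of volume at most $L$ in a compact Riemannian manifold factors, up to homotopy, through a complex of dimension $O(L^{k+1})$ for mod $p$ coefficients, and of dimension $O(L^{(k+2)/2})$ for integer coefficients.
Cohomology operations show that both exponents are optimal.
This answers a question of Gromov, who asked whether any polynomial bound holds for these coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The space of $k$-cycles in a Riemannian manifold is filtered by volume, and min-max theory studies the levels at which its topology appears.
The whole space is usually infinite-dimensional, even up to homotopy.
A basic problem is therefore to find how many dimensions of topology can be reached with a given amount of volume.

Gromov formulated this problem in terms of the \emph{homotopy dimension} of the sublevel sets \cite{gromov2017}.
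For mod 2 cycles he stated a polynomial bound, based on Guth's estimates for towers of Steenrod squares \cite{guth2009}.
He asked whether a polynomial bound also holds for mod $p$ and for integral cycles, noting that compactness arguments do not seem to give even an exponential one.
He also asked for a direct proof that avoids Guth's analysis.

In this paper we answer both questions and find the exact exponents.
The lower bounds have a parallel in the principle of Medina-Mardones and Zhou \cite{mz2025}: cohomology operations commute with all maps between filtered spaces, so the scales at which their images survive limit how closely two filtrations can be compared.
They apply this to a pair of Vietoris--Rips filtrations.
We compare the filtrations of a space of cycles by volume and by dimension.

\medskip
To state the results, let $M$ be a compact Riemannian $n$-manifold, possibly with boundary, let $1 \leq k < n$, and let $G$ be $\Z$ or $\Fp$ for a prime $p$.
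A \emph{family} is a continuous map from a finite complex to the space $\cZ(M)$ of flat $k$-cycles of $(M,\partial M)$ with coefficients in $G$.
We write $\hd_M(L;G)$ for the least $d$ such that every family of cycles of mass at most $L$ is homotopic, in $\cZ(M)$, to one that factors through a finite complex of dimension at most $d$.

\medskip\noindent\textsc{Homotopy dimension.}
Our main results are the following two theorems, whose proofs are completed in \pref{sss:upper} and \pref{sss:lower}.

\begin{introtheorem}\label{thm:upper}
There is a constant $C$, depending only on $M$, such that for every $L>0$ and every prime $p$:
\[
\hd_M(L;\Fp) \leq C L^{k+1}
\qquad\text{and}\qquad
\hd_M(L;\Z) \leq C L^{\frac{k+2}{2}}.
\]
\end{introtheorem}

\begin{introtheorem}\label{thm:lower}
If $M$ is orientable, then for all sufficiently large $L$:
\begin{enumerate}
\item $\hd_M(L;\Fp) \geq c L^{k+1}$, where $c = c(M,p)>0$.
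\item $\hd_M(L;\Z) \geq c L^{\frac{k+2}{2}}$ if $k \leq n-2$, where $c = c(M)>0$.
\end{enumerate}
\end{introtheorem}

The restriction in (2) is necessary, since each component of the space of integral $(n-1)$-cycles is weakly equivalent to a torus.

\medskip\noindent\textsc{Widths of operations.}
For the cube $I^n$, the space of cycles is a $K(G,n-k)$ with fundamental class $a$.
The \emph{width} of a cohomology operation $\theta$ is the infimum of those $L$ for which $\theta(a)$ is non-zero on some family of mass at most $L$.
In \pref{sss:widths} we determine how early an operation of large degree can appear.

\begin{introtheorem}\label{thm:widths}
There are constants $c,C>0$, depending only on $n$, such that the following hold for every prime $p$ and every $j \geq 1$.
\begin{enumerate}
\item For integral cycles with $k \leq n-2$, every operation with values in degree $d$ has width at least $c\,d^{\,2/(k+2)}$, and
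\[
c\,p^{\frac{2j}{k+2}} \leq \wid\big(\rP^{p^{j-1}} \dotsm \rP^{p}\,\rP^{1}\big) \leq C p^{\frac{2j}{k+2}}.
\]
\item For mod $p$ cycles, every operation with values in degree $d$ has width at least $c\,d^{\,1/(k+1)}$, and
\[
c\,p^{\frac{j}{k+1}} \leq \wid\big(\rP^{p^{j-1}} \dotsm \rP^{p}\,\rP^{1}\beta\big) \leq C p \cdot p^{\frac{j}{k+1}}.
\]
\end{enumerate}
\end{introtheorem}

Here $\beta$ is the Bockstein, $\rP^i$ stands for $\mathrm{Sq}^{2i}$ when $p=2$, and integral classes are first reduced mod $p$.
Since the constants in (1) do not depend on $p$, the case $j=1$ says that $\rP^1(a)$ first appears at volume comparable to $p^{2/(k+2)}$.

\section*{Related work}

\subsection*{Minimax volumes}

For mod 2 cycles in the ball, Gromov \cite{gromov2003} and Guth \cite[Theorem~1]{guth2009} proved that $a^N$ has width comparable to $N^{(n-k)/n}$.
Cup powers therefore only certify a dimension of order $L^{n/(n-k)}$.
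Guth's Theorem~2 bounds the degree of a tower of Steenrod squares detected at volume $L$ by $C_\eps L^{k+1+\eps}$, and it provides towers of degree comparable to $L^{k+1}$.
Thus Theorem~\ref{thm:lower}(1) for the ball and $p=2$ is due to him.
Theorem~\ref{thm:upper} has no loss in the exponent, and it yields a factorization, which is stronger than the vanishing of cohomology classes.
We know of no earlier polynomial bound for odd primes or for $\Z$.

\subsection*{Persistent operations}

Persistence modules given by images of Steenrod squares were introduced in \cite{lmt2022}.
Their general theory and their use as quantitative obstructions are developed in \cite{mz2025}.
The width of an operation is Guth's minimax volume, and it plays here the role of the $\img_\theta$-radius of \cite{mz2025}.

\subsection*{Efficient families}

Our families adapt Guth's method of cancelling volume on the skeleton of a grid, and his use of translates \cite[Example~6]{guth2009}.
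The mod $p$ family is parametrized as in necklace splitting \cite{alon1987}.
For even $k$, Guth points to complex hypersurfaces as a source of integral families \cite[Example~5]{guth2009}.
We use instead a rounding argument that works for every $k$.

\subsection*{Supports of families}

The proof of Theorem~\ref{thm:upper} combines several known tools.
These are Gromov's argument by iterated small fillings (\cite{gromov1983}, see also \cite[\S2]{guth2009}), scanning by a moving window \cite{mcduff1975}, the estimate of Urysohn width by Hausdorff content \cite{llnr2022, papasoglu2020}, and the nilpotence of maps that vanish on homology \cite{kelly1965}.
The new step is to organize a family over the poset of its approximate supports, and to truncate the chains of all these supports simultaneously.

\subsection*{Recent developments}

Weyl laws for the widths of cup powers are the subject of \cite{lmn2018, gl2025, staffa2024, weyl2026}.
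Geometric models of the mod $p$ Steenrod operations on spaces of cycles are constructed in \cite{cheng2025}.
Our arguments use neither those Weyl laws nor those models.

\section{Cycles and the volume filtration}

This section fixes our conventions and translates homotopy classes of families into chain maps.
To treat both kinds of coefficients together, we set
\[
r = \begin{cases} 1 & \text{if } G = \Fp, \\ 2 & \text{if } G = \Z, \end{cases}
\qquad\qquad e = k+r.
\]
The exponent in Theorems~\ref{thm:upper} and~\ref{thm:lower} is then $e/r$.
We omit $G$ from the notation.

\subsection{Spaces of cycles}

\subsubsection{}

The norm of $g \in G$ is the least absolute value of an integer representing it, and $\mass$ denotes the associated mass of chains.
The \emph{flat distance} between two relative Lipschitz $k$-cycles is the infimal mass of a relative chain bounded by their difference.
Following \cite{guth2009, gl2025}, $\cZ(M)$ is obtained by identifying cycles at distance zero and completing.
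It is a topological abelian group.
The mass of one of its elements is the least lower limit of the masses of an approximating sequence.
The subspaces $\cZ_L(M) = \{\mass \leq L\}$ form the \emph{volume filtration}.

\subsubsection{}\label{sss:gmt}

A \emph{relative chain} in an open cube $Q \subset \R^\nu$ is a flat chain of finite mass, where equalities, boundaries and masses are considered only inside $Q$.
We use two standard facts, the isoperimetric inequality and the constancy theorem \cite{federer1969, fleming1966}.
\begin{enumerate}
\item A relative cycle $z$ of dimension less than $\nu$ bounds a relative chain of mass at most $C(\nu)\operatorname{diam}(Q)\,\mass(z)$.
\item A relative $\nu$-chain is an integrable function $Q \to G$. If it is a cycle, then it is constant almost everywhere.
\end{enumerate}
In particular, a relative $\nu$-cycle of mass less than the volume of $Q$ is zero.

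\subsection{Families and chain maps}

\subsubsection{}\label{sss:almgren}

Let $F \colon X \to \cZ(M)$ be a family, and let $C_*(X)$ be the integral chains of a fine subdivision of $X$.
Choose a Lipschitz cycle $\varphi(v)$ close to $F(v)$ for each vertex $v$.
Then choose, by induction on dimension, a filling $\varphi(\sigma)$ of $\varphi(\partial\sigma)$ of small mass for each cell $\sigma$.
The result is an \emph{Almgren chain map}
\[
\varphi \colon C_*(X) \to C_{*+k}(M,\partial M).
\]
By refining the subdivision, the masses $\mass(\varphi(\sigma))$ with $\dim\sigma>0$ can be made as small as desired.
The chain homotopy class of $\varphi$ depends only on the homotopy class of $F$, and it is additive in $F$ and natural in $X$.
Almgren's theorem states that this construction gives isomorphisms
\[
\pi_j\,\cZ(M) \cong \rH_{k+j}(M,\partial M;G), \qquad j \geq 0.
\]
See \cite{almgren1962}, \cite[\S1]{guth2009} and \cite[\S3]{gl2025}.

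\state{Proposition}
For every finite complex $X$, the assignment $F \mapsto \varphi$ is a bijection from $[X,\cZ(M)]$ to the chain homotopy classes of chain maps $C_*(X) \to C_{*+k}(M,\partial M)$.

\begin{proof}
It suffices to compare the reduced versions of the two functors.
Both send a cofiber sequence $S^{j-1} \to X' \to X \to S^j \to \Sigma X'$ to an exact sequence of abelian groups, and the comparison map is an isomorphism on spheres.
Apply the five lemma and induction on the number of cells.
\end{proof}

\subsubsection{}\label{sss:doldkan}

For a chain complex $A$, let $K(A)$ be the realization of the simplicial abelian group that corresponds under the Dold--Kan equivalence to
\[
\dotsb \to A_{k+2} \to A_{k+1} \to \ker(A_k \to A_{k-1}),
\]
with the last term in degree zero.
Then $\pi_j K(A) = \rH_{k+j}(A)$.
A chain map $C_*(X) \to A_{*+k}$ defines a map $X \to K(A)$, naturally in $A$ and in the ordered simplicial complex $X$.
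This identifies chain homotopy classes with $[X,K(A)]$ \cite[III.2]{gj1999}.

Consequently, a family factors up to homotopy through a map $X \to Y$ of finite complexes if and only if the associated map $X \to K(C_*(M,\partial M))$ does.

\subsection{Changing the manifold}

\subsubsection{}\label{sss:change}

The next lemma lets us prove upper bounds on closed manifolds and lower bounds on the cube.
Let $DM$ be the double of $M$, with any Riemannian metric.

\state{Lemma}
There is a constant $C$, independent of $G$ and $L$, such that:
\begin{enumerate}
\item $\hd_M(L) \leq \hd_{DM}(CL)$.
\item $\hd_{I^n}(L) \leq \hd_M(CL)$ if $M$ is orientable.
\end{enumerate}

\begin{proof}
In each case we give a map $R$ of relative chain complexes that increases mass by a bounded factor and has a left inverse up to chain homotopy.
Such a map acts continuously on cycles and preserves Almgren chain maps.
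By \pref{sss:doldkan}, a factorization of $R \circ F$ then yields one of $F$.

For (1), let $R(z) = z - \bar z$, where $\bar z$ is the mirror image of $z$.
Excision of the mirror copy of $M$ gives a left inverse.

For (2), replace $I^n$ by the simplex $\Delta^n$, to which it is bi-Lipschitz equivalent.
Take the barycentric subdivision of a Lipschitz triangulation of $M$.
Let $f_i \colon \Delta^n \to M$ be its top simplices, with vertices ordered by the dimensions of the faces they subdivide.
Let $\epsilon_i = \pm 1$ record whether $f_i$ preserves orientation, and put $R = \sum_i \epsilon_i (f_i)_\#$.
Two simplices with a common facet parametrize it in the same way and have opposite signs.
Hence $R$ sends chains in $\partial\Delta^n$ to chains in $\partial M$.
Excision of the complement of one simplex gives a left inverse, up to sign.
\end{proof}

\section{Persistent cohomology operations}

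In this section $M = I^n$ and $n \geq e$, and constants depend only on $n$.
We show that Steenrod powers of large degree survive down to low levels of the volume filtration.

\subsection{Operations as obstructions}

\subsubsection{}\label{sss:obstruction}

By \pref{sss:almgren}, $\cZ(I^n)$ is weakly equivalent to $K(G,n-k)$.
Its fundamental class $a$ assigns to an $(n-k)$-cycle $\xi$ in the domain of a family the multiplicity of the relative $n$-cycle $\varphi(\xi)$.

Let $\theta \colon \rH^{n-k}(-;G) \to \rH^d(-;A)$ be a cohomology operation, where $A$ is any abelian group.
The classes $\theta(a|_{\cZ_L})$ are compatible with restriction as $L$ varies.
When $\theta$ is linear, they span a submodule of the persistent image $\img_\theta$ of \cite{mz2025}.
In general, we set
\[
\wid(\theta) = \inf\{L \mid \theta(F^*a) \neq 0 \text{ for some family } F \text{ in } \cZ_L(I^n)\}.
\]

\state{Lemma}
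If $L > \wid(\theta)$, then $\hd_{I^n}(L) \geq d$.

\begin{proof}
Choose $F$ in $\cZ_L(I^n)$ with $\theta(F^*a) \neq 0$.
If $F \simeq F' \circ g$ with $g \colon X \to Y$, then naturality gives $\theta(F^*a) = g^*\theta(F'^*a)$.
So $\rH^d(Y;A) \neq 0$.
\end{proof}

\subsection{Families in low codimension}

\subsubsection{}\label{sss:lowcodim}

We first work in $I^e$, where $k$-cycles have codimension $r$.

\state{Proposition}
Let $N \geq 1$.
\begin{enumerate}
\item For $G = \Fp$, there is a family $F$ in $\cZ(I^e)$ of mass at most $CpN^{1/e}$ such that $(\beta F^*a)^N \neq 0$.
\item For $G = \Z$, there is a family $F \colon \mathbb{CP}^N \to \cZ(I^e)$ of mass at most $CN^{2/e}$ such that $F^*a$ generates $\rH^2(\mathbb{CP}^N;\Z)$.
\end{enumerate}

\medskip
Both constructions sweep a grid one cube at a time.
Let $s = 1/\lceil N^{1/e}\rceil$, and divide $I^e$ into cubes $A_1,\dots,A_T$ of side $s$.
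Then
\begin{equation}\label{eq:count}
(N+T)\,s^k \leq C N^{r/e}.
\end{equation}
Fix linear forms $\ell$ and $\ell'$ such that no two of $\ell,\ell',x_1,\dots,x_e$ are proportional.
Let $A_i(\tau)$ be the sublevel set of $\ell$ in $A_i$ that contains a fraction $\tau$ of its volume.
We take it to be empty for $\tau \leq 0$ and all of $A_i$ for $\tau \geq 1$.
Put
\[
E_t = \bigcup_i A_i(t-i+1), \qquad 0 \leq t \leq T.
\]
We identify these regions with the $e$-chains they define.

\subsubsection{}

We begin with finite coefficients, where multiplicities are automatically bounded.

\begin{proof}[Proof of (1)]
Let $J$ be the join of $2N+1$ copies of $\Fp$.
To a point of $J$ with weights $\lambda_0,\dots,\lambda_{2N}$ and labels $g_0,\dots,g_{2N}$, assign the chain
\[
\sum_{l=0}^{2N} g_l\,(E_{t_l} - E_{t_{l-1}}),
\qquad t_l = T(\lambda_0+\dots+\lambda_l), \quad t_{-1} = 0.
\]
This assignment is continuous in mass.
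Adding $g$ to every label adds $g\,I^e$ to the chain, so its relative boundary defines a family $F$ on $X = J/\Fp$.
A loop in $X$ with monodromy $g$ sweeps out $g\,I^e$.
Hence $F^*a$ is, up to sign, the class of the covering $J \to X$.

Since $J$ is $(2N-1)$-connected, the cohomology of $K(\Fp,1)$ injects into that of $X$ in degrees up to $2N$.
Therefore $(\beta F^*a)^N \neq 0$.

Each cycle of $F$ is supported in the union of the $k$-skeleton of the grid and $2N$ hyperplane sections of single cubes.
Its mass is at most $Cp(T+N)s^k$, and \eqref{eq:count} applies.
\end{proof}

\subsubsection{}

Over $\Z$, multiplicities can accumulate on the grid.
We remove them by subtracting a null-homotopic family.

\begin{proof}[Proof of (2)]
Translate the infinite grid by $(s/2,\dots,s/2)$, and let $A'_1,\dots,A'_{T'}$ be its cubes that meet $I^e$.
Define $A'_j(\tau')$ and $E'_{t'}$ as before, using $\ell'$.
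Set
\[
c_{ij}(\tau,\tau') = \big(\partial A_i(\tau)\big) \res A'_j(\tau').
\]
No facet of $A_i(\tau)$ lies in the same hyperplane as a facet of $A'_j(\tau')$, so this $(k+1)$-chain is continuous in the flat topology.
It is a sum of boundedly many convex polytopes of diameter at most $Cs$, which gives $\mass(\partial c_{ij}(\tau,\tau')) \leq Cs^k$.
It vanishes unless $A_i$ meets $A'_j$, and each cube of either grid meets at most $2^e$ cubes of the other.

Consider the relative cycles
\[
z(t,t') = \partial\big((\partial E_t) \res E'_{t'}\big) = \sum_{i,j} \partial c_{ij}(t-i+1,\ t'-j+1).
\]
They vanish on the boundary of $[0,T] \times [0,T']$, so they define a family $z$ on $S^2$.
We claim that $z^*a$ is a generator.
Subdivide the parameter domain into small rectangles $[t_0,t_1] \times [t'_0,t'_1]$, and write $H = E_{t_1} - E_{t_0}$ and $H' = E'_{t'_1} - E'_{t'_0}$.
An Almgren chain map sends the edges $\{t\} \times [t'_0,t'_1]$ and $[t_0,t_1] \times \{t'\}$ to $(\partial E_t) \res H'$ and $-(\partial E'_{t'}) \res H$, and it sends the rectangle to $H \cap H'$.
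The chains $H \cap H'$ add up to $I^e$, which proves the claim.

Let $W$ be the real vector space spanned by the relative cycles $\partial c_{ij}(1,1)$.
Select among them a basis $b_\alpha = \partial c_\alpha(1,1)$, which has at most $2^eT$ elements.
At integer points, $z$ takes values in $W$.
Let $\bar z \colon S^2 \to W$ interpolate these values bilinearly on each unit square.
Only boundedly many summands of $z$ vary on such a square, so, as real chains,
\begin{equation}\label{eq:round1}
\mass\big(z(x) - \bar z(x)\big) \leq Cs^k \qquad \text{for all } x \in S^2.
\end{equation}
For $\rho \in \R$, define the integral cycle
\[
b_\alpha(\rho) = \lfloor\rho\rfloor\, b_\alpha + \partial c_\alpha\big(1,\ \rho - \lfloor\rho\rfloor\big).
\]
It is continuous in $\rho$, vanishes at $\rho = 0$, and satisfies
\begin{equation}\label{eq:round2}
\mass\big(b_\alpha(\rho) - \rho\, b_\alpha\big) \leq Cs^k.
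\end{equation}

We identify $\mathbb{CP}^N$ with the $N$-th symmetric product of $S^2$.
Given $x_1,\dots,x_N \in S^2$, write $\sum_l \bar z(x_l) = \sum_\alpha \rho_\alpha b_\alpha$ and set
\[
F(x_1,\dots,x_N) = \sum_l z(x_l) - \sum_\alpha b_\alpha(\rho_\alpha).
\]
This is a continuous family of integral cycles.
By \eqref{eq:round1} and \eqref{eq:round2}, its mass is at most $C(N+T)s^k$, and \eqref{eq:count} applies.
Scaling every $\rho_\alpha$ to zero deforms $F$ to $\sum_l z(x_l)$, whose restriction to $\mathbb{CP}^1$ is $z$.
Hence $F^*a$ is a generator.
\end{proof}

\subsection{Steenrod powers}

\subsubsection{}\label{sss:powers}

Passing from $I^e$ to $I^n$ suspends the fundamental class.
This destroys its cup powers, but it preserves the values of stable operations.
Let
\[
\theta_{p,j} =
\begin{cases}
\rP^{p^{j-1}} \dotsm \rP^p\,\rP^1\beta & \text{if } G = \Fp, \\
\rP^{p^{j-1}} \dotsm \rP^p\,\rP^1 & \text{if } G = \Z.
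\end{cases}
\]
In both cases, $\theta_{p,j}(a)$ has degree $2p^j + n - e$.

\state{Theorem}
The width of $\theta_{p,j}$ is at most $Cp \cdot p^{j/e}$ if $G = \Fp$, and at most $Cp^{2j/e}$ if $G = \Z$.

\begin{proof}
Let $F \colon X \to \cZ(I^e)$ be the family of \pref{sss:lowcodim} with $N = p^j$.
Let $\xi \in \rH^2(X;\Fp)$ be $\beta F^*a$ in the first case, and the reduction of $F^*a$ in the second.
Since $\rP^i$ is the $p$-th power in degree $2i$, we have $\theta_{p,j}(F^*a) = \xi^N \neq 0$.
This settles the case $n = e$.

If $n>e$, put $\widetilde F(x,y) = F(x) \times \{y\}$ for $y \in I^{n-e}$.
These relative cycles vanish for $y \in \partial I^{n-e}$, so they form a family on $X \times S^{n-e}$ with the same mass bound.
Multiplying an Almgren chain map for $F$ by small cells of $I^{n-e}$ shows that $\widetilde F^*a = \pm F^*a \times \iota$, where $\iota$ is the fundamental class of the sphere.
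Stability gives $\theta_{p,j}(\widetilde F^*a) = \pm\,\xi^N \times \iota \neq 0$.
\end{proof}

\section{Supports and their thickenings}

In this section $M$ is closed and isometrically embedded in $\R^\nu$, with $\nu > k+2$.
We fix an open tubular neighborhood $V$ of $M$.
For an open set $U \subset \R^\nu$, we write $C_*(U)$ for its polyhedral chains with coefficients in $G$.
These compute $\rH_*(U;G)$, so we may use $C_*(V)$ in place of $C_*(M)$ in \pref{sss:almgren}.
Almgren chain maps can be chosen polyhedral, with supports arbitrarily close to $M$.
No constant below depends on $G$.

\subsection{Localization}

\subsubsection{}\label{sss:localization}

For $s>0$, let $Q = (-s,s)^\nu$.
For a finite set $S \subset s\Z^\nu$, let
\[
\Omega(S) = \bigcup_{q \in S} (q+3Q).
\]
We show that every family is carried by such sets, with a bound on $|S|$ that does not involve the number of parameters.

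\state{Proposition}
There are $C_1, s_0 > 0$, depending only on $M$, with the following property.
Let $s<s_0$, and let $F \colon X \to \cZ_L(M)$ be a family.
After subdividing $X$, there are sets $S(\sigma) \subset s\Z^\nu$, one for each simplex $\sigma$, and a chain map $\psi \colon C_*(X) \to C_{*+k}(V)$ representing $F$, such that:
\begin{enumerate}
\item $S(\sigma') \subset S(\sigma)$ whenever $\sigma'$ is a face of $\sigma$.
\item $|S(\sigma)| \leq C_1 L s^{-k}$, and $S(\sigma)$ lies within distance $2\sqrt\nu\,s$ of $M$.
\item $\psi(\sigma)$ is supported in $\Omega(S(\sigma))$.
\end{enumerate}

\begin{proof}
Let $\eps = \eps(\nu)>0$ be a small constant, to be fixed in Step 2.

\smallskip\noindent\emph{Step 1: the sets.}
For $q \in s\Z^\nu$ and a Lipschitz cycle $z$, put
\[
h_q(z) = s^{-k-1}\inf\{\mass(w) \mid \partial w = z \text{ in } q+2Q\}.
\]
This function is Lipschitz for the flat distance, so it extends to $\cZ(M)$.
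It vanishes on $\cZ(M)$ unless $q+2Q$ meets $M$.
The cubes $q+2Q$ have bounded overlap, so \pref{sss:gmt}(1) gives
\begin{equation}\label{eq:sum}
\sum_q h_q(z) \leq C s^{-k}\,\mass(z).
\end{equation}
Subdivide $X$ until each $h_q \circ F$ varies by less than $\eps/4$ on each simplex, and let
\[
S(\sigma) = \{q \mid h_q(F(v)) \geq \eps/2 \text{ for some vertex } v \text{ of } \sigma\}.
\]
Property (1) is clear.
At any point $x \in \sigma$ we have $h_q(F(x)) \geq \eps/4$ for all $q \in S(\sigma)$, so \eqref{eq:sum} gives (2).

We take the subdivision fine enough to support a polyhedral Almgren chain map $\varphi$, with supports within distance $s$ of $M$, that satisfies
\[
\mass(\varphi(\sigma)) < \eps s^{k+\dim\sigma} \ \text{ if } \dim\sigma>0,
\qquad
h_q(\varphi(v)) < \eps \ \text{ if } q \notin S(v).
\]

\smallskip\noindent\emph{Step 2: a null-homotopy away from the sets.}
Give $\R^\nu$ a cubical grid of mesh $\mu < s/10$, and let $D(y,z) = z-y$.
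For a cell $\tau \times \sigma$ of $\R^\nu \times X$, define the relative chain in $Q$
\[
\Phi(\tau \times \sigma) = D_\#\big(\tau \times \varphi(\sigma)\big).
\]
Then $\Phi$ is a chain map of degree $k$.
For $\mu$ small enough, $\mass(\Phi(\lambda)) < \eps s^{k+\dim\lambda}$ for every cell $\lambda$ of positive dimension.

Call $\tau \times \sigma$ \emph{light} if the $\ell^\infty$-distance from $\tau$ to $S(\sigma)$ exceeds $s$.
By (1), the light cells form a subcomplex.
Let $(y,v)$ be a light vertex, and let $q$ be a point of $s\Z^\nu$ nearest to $y$.
Then $q \notin S(v)$ and $y+Q \subset q+2Q$.
Hence $\Phi(y,v)$ bounds a relative chain $\Psi(y,v)$ of mass less than $\eps s^{k+1}$.

Using \pref{sss:gmt}(1) and induction on dimension, extend $\Psi$ to the light cells of dimension less than $\nu-k$, so that
\[
\partial\Psi(\lambda) = \Phi(\lambda) - \Psi(\partial\lambda),
\qquad
\mass(\Psi(\lambda)) \leq C(\nu)\,\eps s^{k+\dim\lambda+1}.
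\]
The constant depends only on $\nu$, because the induction has at most $\nu$ stages and each cell involved has at most $2\nu$ facets.
We choose $\Psi(\lambda) = 0$ whenever the cycle to be filled is zero.

If $\lambda$ is light of dimension $\nu-k$, then $\Phi(\lambda) - \Psi(\partial\lambda)$ is a relative $\nu$-cycle of mass at most $C(\nu)\,\eps s^\nu$.
We fix $\eps$ so that this is less than the volume of $Q$.
By \pref{sss:gmt}(2),
\begin{equation}\label{eq:top}
\Phi(\lambda) = \Psi(\partial\lambda) \qquad \text{for every light cell of dimension } \nu-k.
\end{equation}
Both $\Phi$ and $\Psi$ vanish on $\tau \times \sigma$ when $\dist(\tau,M) > (1+\sqrt\nu)s$.
So \eqref{eq:top} consists of finitely many non-trivial identities between $G$-valued functions on $Q$.

\smallskip\noindent\emph{Step 3: duality.}
Choose $y_0 \in Q$ at which these identities hold, and such that the grid translated by $y_0$ is in general position with respect to all the chains $\varphi(\sigma)$.
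Define cochains on $\R^\nu \times X$, of degrees $\nu-k$ and $\nu-k-1$, by
\[
u(\lambda) = \Phi(\lambda)(y_0),
\qquad
w(\lambda) = \begin{cases} \Psi(\lambda)(y_0) & \text{if } \lambda \text{ is light}, \\ 0 & \text{otherwise}. \end{cases}
\]
Then $u$ is a cocycle, and $u - \delta w$ vanishes on light cells by \eqref{eq:top}.

Let $\tau^*$ be the cell dual to $\tau+y_0$.
A finitely supported cochain $f$ on $\R^\nu \times X$ determines a map
\[
\widehat f(\sigma) = \sum_\tau \pm f(\tau \times \sigma)\,\tau^*.
\]
With the usual signs of Poincar\'e duality, which depend only on dimensions, cocycles give chain maps and coboundaries give null-homotopic chain maps.

By the definition of $D$, the value $u(\tau \times \sigma)$ is, up to the same sign, the intersection number of $\tau+y_0$ with $\varphi(\sigma)$.
Thus $\widehat u$ is the cellular approximation of $\varphi$ on the dual grid.
It is chain homotopic to $\varphi$ within distance $C\mu$ of the supports of $\varphi$.
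Let $\psi$ be the chain map determined by $u - \delta w$.
All the chains and homotopies above lie within distance $Cs$ of $M$, so $\psi$ is chain homotopic to $\varphi$ in $V$ when $s_0$ is small.

Finally, $\tau^*$ occurs in $\psi(\sigma)$ only if $\tau \times \sigma$ is not light.
In that case $\tau^*$ lies within $\ell^\infty$-distance $2s+2\mu < 3s$ of $S(\sigma)$.
This proves (3).
\end{proof}

\subsection{Monotone thickenings}

\subsubsection{}\label{sss:content}

The $e$-dimensional \emph{Hausdorff content} of a subset of a metric space is the infimum of $\sum_i \rho_i^{\,e}$ over its covers by balls of radii $\rho_i$.

\state{Proposition} (\cite{llnr2022, papasoglu2020})
For every integer $e \geq 1$ there is $\eps_e>0$ with the following property.
Let $A$ be a compact metric space in which every ball of radius $R$ has $e$-dimensional Hausdorff content less than $\eps_e R^e$.
Then there is a continuous map from $A$ to a simplicial complex of dimension at most $e-1$ whose fibers have diameter at most $R$.

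\medskip
For any $R'>R$, the preimages of the open stars of a fine subdivision then give a finite open cover of $A$, of multiplicity at most $e$, by sets of diameter less than $R'$.

\subsubsection{}\label{sss:thickening}

We need to kill the high-dimensional homology of $\Omega(S)$ in a way that is monotone in $S$.
Given a finite set $S \subset \R^\nu$ and $t>0$, call an open Euclidean ball $B$ a \emph{$t$-ball} if its radius is at most $t\,|S \cap B|^{1/e}$.
Let $U_t(S)$ be the union of all $t$-balls.
This open set increases with $t$ and with $S$.
It contains the $t$-neighborhood of $S$, and it lies within distance $2t|S|^{1/e}$ of $S$.

\state{Lemma}
There is $\Lambda = \Lambda(e)$ such that, for every compact $A \subset U_t(S)$, the inclusion $A \to U_{\Lambda t}(S)$ factors up to homotopy through a complex of dimension at most $e-1$.

\begin{proof}
Let $\Lambda \geq 100$, $U = U_{\Lambda t}(S)$, and $d(y) = \dist(y,\R^\nu \setminus U)$.
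Give $A$ the distance ratio metric of $U$ \cite{vuorinen1988},
\[
\varrho(y,y') = \log\Big(1 + \frac{|y-y'|}{\min\{d(y),d(y')\}}\Big).
\]
The triangle inequality for $\varrho$ holds because $d$ is $1$-Lipschitz.

Fix $y \in A$, and write $d = d(y)$ and $R = \log(5/4)$.
The $\varrho$-ball of radius $R$ about $y$ lies in the closed Euclidean ball $\bar B(y,d/4)$.
The ball $B(y,2d)$ is not contained in $U$, so it is not a $\Lambda t$-ball.
This means that
\begin{equation}\label{eq:sparse}
t^e\,|S \cap B(y,2d)| < (2d/\Lambda)^e.
\end{equation}

Suppose that a $t$-ball of radius $\rho$ meets $\bar B(y,d/4)$.
Its $\Lambda$-fold dilate is a $\Lambda t$-ball and so lies in $U$.
Therefore $(\Lambda-1)\rho - d/4 \leq d$, which gives $\rho < d/50$.
By the Vitali covering lemma, there are disjoint $t$-balls $B_i$ of this kind, with radii $\rho_i$, such that the balls $5B_i$ cover $A \cap \bar B(y,d/4)$.
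All the balls $5B_i$ lie in $B(y,d/2)$.
Disjointness and \eqref{eq:sparse} give $\sum_i \rho_i^{\,e} < (2d/\Lambda)^e$.

The $\varrho$-diameter of $5B_i$ is at most $20\rho_i/d$.
Thus the $\varrho$-ball of radius $R$ about $y$ has content at most $(40/\Lambda)^e$.
We fix $\Lambda$ so that this is less than $\eps_e R^e$.

By \pref{sss:content}, $A$ has a finite open cover $\{O_\alpha\}$ of multiplicity at most $e$ by non-empty sets of $\varrho$-diameter less than $\log 2$.
Pick $y_\alpha \in O_\alpha$.
If $y \in O_\alpha$, then $y_\alpha$ belongs to the convex set $B(y,d(y)) \subset U$.
So the points $y_\alpha$ define a piecewise affine map from the nerve of the cover to $U$.
A partition of unity maps $A$ to the nerve, and straight segments in $U$ join the composite to the inclusion.
\end{proof}

\subsection{Truncation}

\subsubsection{}\label{sss:truncation}

For an open set $U \subset \R^\nu$, let $C^+(U) \subset C_*(U)$ be the following subcomplex.
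It contains all chains of degree at least $e$, and none of degree less than $e-1$.
In degree $e-1$ it consists of the boundaries if $G = \Fp$, and of the cycles with torsion homology class if $G = \Z$.
Put $C^-(U) = C_*(U)/C^+(U)$.
Both constructions are functorial for inclusions.

\state{Lemma}
\begin{enumerate}
\item The map $C^+(U_t(S)) \to C^+(U_{\Lambda t}(S))$ is zero on homology.
\item For finite $S \subset s\Z^\nu$, the space $K(C^-(\Omega(S)))$ is homotopy equivalent to a CW complex of dimension at most $C_2|S|$, where $C_2 = C_2(\nu)$.
\end{enumerate}

\begin{proof}
(1) The homology of $C^+(U)$ consists of the groups $\rH_j(U;G)$ for $j \geq e$, together with the torsion of $\rH_{e-1}(U;\Z)$ when $G = \Z$.
Each such class comes from a class of the same kind on a compact subset of $U$.
A complex of dimension at most $e-1$ has no homology above that degree, and its integral homology in that degree is torsion-free.
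The claim now follows from \pref{sss:thickening}.

\smallskip
(2) If $G = \Fp$, the components of this space are contractible.
If $G = \Z$, they are aspherical, with fundamental group $\rH_{k+1}(\Omega(S);\Z)$ modulo torsion.
So they are homotopy equivalent to tori, of dimension equal to the rank of that group.
The set $\Omega(S)$ is a union of $|S|$ open cubes, each meeting boundedly many others.
By the nerve theorem, the rank is at most $C_2|S|$.
\end{proof}

Part (2) explains the two exponents.
Over $\Z$ we can retain one more degree of homology, because $K(\Z,1)$ is finite-dimensional while $K(\Fp,1)$ is not.

\subsubsection{}\label{sss:ghost}

A map of diagrams of complexes that vanishes on homology need not vanish in the derived category.
The following well-known lemma (compare \cite{kelly1965}) says that a long enough composite of such maps does.
The required length is independent of the shape of the diagram.

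\state{Lemma}
Let $A^0 \to A^1 \to \dots \to A^\nu$ be maps of complexes in an abelian category, each zero on homology.
If every $A^i$ has homology only in degrees $0,\dots,\nu-1$, then the composite is zero in the derived category.

\begin{proof}
We show by induction that $A^0 \to A^i$ lifts to the truncation $\tau_{\geq i}A^i$.
This is clear for $i=0$.
The composite
\[
\tau_{\geq i}A^i \to \tau_{\geq i}A^{i+1} \to \rH_i(A^{i+1})[i]
\]
factors through the zero map $\rH_i(A^i)[i] \to \rH_i(A^{i+1})[i]$.
By the truncation triangle, its first arrow lifts to $\tau_{\geq i+1}A^{i+1}$.
This completes the induction, and $\tau_{\geq\nu}A^\nu$ is acyclic.
\end{proof}

\section{Dimension estimates}

We now combine the previous two sections to prove the theorems of the introduction.

\subsection{The upper bound}

\subsubsection{}\label{sss:upper}

By \pref{sss:change}(1), it suffices to prove Theorem~\ref{thm:upper} for closed manifolds.

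\state{Theorem}
If $M$ is closed, then $\hd_M(L) \leq CL^{e/r}$ for all $L>0$, where $C$ depends only on $M$.

\medskip
The proof has three steps.
\begin{enumerate}
\item[(a)] Choose the scale $s$ so that $\nu$ successive thickenings of each support stay in $V$.
\item[(b)] Factor the family through a homotopy colimit of the spaces $K(C^-(\Omega(S)))$.
\item[(c)] Bound the dimension of this homotopy colimit.
\end{enumerate}

\begin{proof}
(a) For a small $\eta \in (0,s_0)$, set
\[
s = \eta\,\max\{L,1\}^{-1/r},
\qquad
\kappa = \lfloor C_1 L s^{-k} \rfloor.
\]
Let $\cP$ be the finite poset, ordered by inclusion, of the sets $S \subset s\Z^\nu$ that have at most $\kappa$ elements and lie within distance $2\sqrt\nu\,s$ of $M$.
Put $t_i = 3\sqrt\nu\,\Lambda^i s$.
Since $e = k+r$,
\[
s\,\kappa^{1/e} \leq (C_1 L s^{r})^{1/e} \leq (C_1\eta^r)^{1/e}.
\]
So we can fix $\eta$, depending only on $M$, such that for every $S \in \cP$
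\[
\Omega(S) \subset U_{t_0}(S) \subset U_{t_1}(S) \subset \dots \subset U_{t_\nu}(S) \subset V.
\]

\smallskip
(b) All these sets are monotone in $S$.
We regard their chains as complexes in the abelian category of functors from $\cP$ to abelian groups, with $C_*(V)$ a constant functor.
Open subsets of $\R^\nu$ have no homology in degrees $\geq \nu$.
By \pref{sss:truncation}(1) and \pref{sss:ghost}, the map $C^+(U_{t_0}) \to C^+(U_{t_\nu})$ is zero in the derived category.
Hence so is $C^+(\Omega) \to C_*(V)$.
It follows that, in the derived category, the inclusion factors as
\begin{equation}\label{eq:factor}
C_*(\Omega) \to C^-(\Omega) \to C_*(V).
\end{equation}

The functor $A \mapsto \hocolim_{\cP} K(A)$ takes quasi-isomorphisms to homotopy equivalences, so it descends to the derived category.
Apply it to \eqref{eq:factor}, and project the homotopy colimit of the constant diagram onto its value.
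We find that the natural map
\begin{equation}\label{eq:natural}
\hocolim_{S \in \cP} K\big(C_*(\Omega(S))\big) \to K\big(C_*(V)\big)
\end{equation}
factors up to homotopy through
\[
Y = \hocolim_{S \in \cP} K\big(C^-(\Omega(S))\big).
\]

Now let $F \colon X \to \cZ_L(M)$ be a family, and take $S(\sigma)$ and $\psi$ from \pref{sss:localization}.
The assignment $\sigma \mapsto S(\sigma)$ is a map from the face poset of $X$ to $\cP$.
The restrictions of $\psi$ give compatible maps from the closed simplices $\sigma$ to $K(C_*(\Omega(S(\sigma))))$, and hence a map
\[
X \simeq \hocolim_{\sigma} \sigma \longrightarrow \hocolim_{S \in \cP} K\big(C_*(\Omega(S))\big).
\]
Its composite with \eqref{eq:natural} is homotopic to the map defined by $\psi$.
So the map $X \to K(C_*(V))$ associated to $F$ factors up to homotopy through $Y$.

\smallskip
(c) The space $Y$ is built by attaching $\Delta^j \times K(C^-(\Omega(S_0)))$ along $\partial\Delta^j \times K(C^-(\Omega(S_0)))$, once for each chain $S_0 \subsetneq \dots \subsetneq S_j$ in $\cP$.
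Such a chain has $j \leq \kappa$.
By \pref{sss:truncation}(2), cellular approximation and the gluing lemma, $Y$ is homotopy equivalent to a CW complex of dimension at most $(1+C_2)\kappa$.
The image of $X$ lies in a finite subcomplex, so \pref{sss:doldkan} gives
\[
\hd_M(L) \leq (1+C_2)\,\kappa.
\]
For $L \geq 1$ we have $\kappa \leq C_1\eta^{-k}L^{1+k/r} = C_1\eta^{-k}L^{e/r}$.
For $L<1$, the integer $\kappa$ is bounded, and it is zero once $L < \eta^k/C_1$.
The same estimate therefore holds after enlarging the constant.
\end{proof}

\subsection{Sharpness}

\subsubsection{}\label{sss:lower}

The Steenrod powers of \pref{sss:powers} provide the matching lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By \pref{sss:change}(2), we may take $M = I^n$.
If $G = \Z$, choose $p=2$.
By \pref{sss:powers}, $\wid(\theta_{p,j}) \leq C'p^{jr/e}$ with $C' = C'(n,p)$.
For large $L$, let $j \geq 1$ be the largest integer with $C'p^{jr/e} < L$.
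Then \pref{sss:obstruction} gives
\[
\hd_{I^n}(L) \geq 2p^j \geq \tfrac{2}{p}\,(L/C')^{e/r}. \qedhere
\]
\end{proof}

\subsubsection{}\label{sss:widths}

In the other direction, the dimension bound controls all operations at once.

\begin{proof}[Proof of Theorem~\ref{thm:widths}]
Let $\theta$ take values in degree $d$.
If $L>\wid(\theta)$, then \pref{sss:obstruction} and Theorem~\ref{thm:upper} give $d \leq CL^{e/r}$.
Thus $\wid(\theta) \geq c\,d^{\,r/e}$ with $c = c(n)$.
For $\theta_{p,j}$ we have $d \geq 2p^j$, and the upper bounds were proved in \pref{sss:powers}.
\end{proof}

For example, families of curves of length at most $L$ in an orientable manifold of dimension at least $3$ reach homotopy dimension of order $L^2$ with mod $p$ coefficients, but only of order $L^{3/2}$ with integer coefficients.
Our estimates determine $\hd_M(L)$ up to a multiplicative constant.
We do not know whether $\hd_M(L)/L^{e/r}$ converges.

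\end{document}
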